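\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gH}{\mathfrak{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\tB}{\widetilde{\mathbb{B}}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
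\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Oi}{O(|t|^{-\infty})}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Scattering of bosonic clusters]{Scattering of bound clusters of bosons in the mean-field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study collisions of self-bound clusters of bosons in three dimensions. Each cluster has of order $N$ particles, and the pair potential is $N^{-1}w$ with $w$ of short range, for instance the attractive Yukawa potential. For large $N$, we approximate the exact incoming scattering states in norm by a superposition, over all phases, of Hartree multi-solitons with Bogoliubov fluctuations. When finitely many particles hit a single cluster, we show that the many-body scattering operator converges to that of the linearized Hartree equation.
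\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the scattering theory of the Hamiltonian
\begin{equation}\label{eq:H}
H_n=\sum_{i=1}^n-\Delta_{x_i}+\frac1N\sum_{1\le i<l\le n}w(x_i-x_l)
\end{equation}
on the bosonic space $\gH^n=\bigotimes_{\rm sym}^n\gH$, $\gH=L^2(\R^3)$, when $N$ is large and $n$ is of order $N$. There is no external field. The function $w$ is real and even, and
\begin{equation}\label{eq:w}
|w(x)|\le C_k|x|^{-1}\la x\ra^{-k}\qquad\text{for all }k\ge0 .
\end{equation}
The main example is the Yukawa potential $w(x)=-e^{-|x|}/|x|$. When the attraction is strong enough the particles bind into clusters. We ask what happens when such clusters collide with each other or with single particles.

\subsection{Bound clusters}

\subsubsection*{Hartree theory}
A cluster of about $Nm$ particles should be described by a minimizer for
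$$
e(m)=\inf_{\|u\|^2=m}\cE(u),\qquad \cE(u)=\|\nabla u\|^2+V(u),\qquad V(u)=\frac12\int(w*|u|^2)|u|^2 .
$$
If $e(m)<0$, there is a minimizer $Q>0$ with $\int xQ^2=0$. It solves $hQ=0$, where $h=-\Delta+w*Q^2+\omega$ and $\omega>0$. Let $K$ be the operator with kernel $Q(x)w(x-y)Q(y)$ and put $L_+=h+2K$. We call $m$ \emph{admissible} if $e(m)<0$, the minimizer is unique up to translation and phase, and for some $c>0$
\begin{equation}\label{eq:nondeg}
\la f,L_+f\ra\ge c\|f\|^2\qquad\text{for all }f\perp Q,\partial_1Q,\partial_2Q,\partial_3Q .
\end{equation}
For the Yukawa potential, Lv and Zhang \cite[Theorems 1.1 and 1.2]{LZ} proved that $e(m)<0$ exactly when $m$ exceeds an explicit threshold, and that every such $m$ is admissible.

\subsubsection*{Many-body ground states}
The energy $E(n)=\inf\sigma(H_n)$ does not change if the symmetry constraint is dropped. By a theorem of Lewin, Nam and Rougerie \cite[Theorem 1.1]{LNR}, which holds for every $w$ satisfying \eqref{eq:w} and every $m>0$,
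\begin{equation}\label{eq:LNR}
E(n)/N\to e(m)\qquad\text{when }N\to\infty,\quad n/N\to m .
\end{equation}
The next order is delicate because of translation invariance. It was found by Brooks and Seiringer \cite{BS} under hypotheses like ours, and they also constructed approximate ground states which condense. Scattering channels, however, are built from exact eigenfunctions. We will need to know these in norm, together with their spatial decay.

\subsection{Collisions}

\subsubsection*{The mean-field prediction}
An incoming scattering state is a solution of the Schr\"odinger equation which, as $t\to-\infty$, approaches a product of freely moving bound states. For fixed $N$ such states exist and are asymptotically complete \cite{SS}, but the general theory does not say how to compute them.

In physics the answer for large $N$ has been in use since the 1970s. Collisions of clusters should be governed by the Hartree equation
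\begin{equation}\label{eq:Hartree}
i\partial_tu=-\Delta u+(w*|u|^2)u
\end{equation}
with one soliton for each incoming cluster, and light projectiles should be governed by its linearization. This is Witten's description of baryon--baryon and meson--baryon scattering at large $N$ \cite{Witten}. Its fermionic version underlies the mean-field theory of heavy-ion collisions \cite{Negele}. Yoon and Negele \cite{YN} confirmed it to leading order for the exactly solvable $\delta$-interaction on the line. We know of no proof for a model that is not exactly solvable.

\subsubsection*{Rigorous results}
For prescribed condensed data at time zero, \eqref{eq:Hartree} and its Bogoliubov correction are well understood \cite{Hepp,GV,RS,GM,LNS,NN}. The errors generally grow at least exponentially in time. Bounds for much longer times are available when the condensate disperses \cite{DL,NRS,BDFGL}, which a soliton does not do; see also \cite{BBM} for a norm approximation with linearly growing error. On the side of the nonlinear equation, solitons and multi-solitons are studied in \cite{FTY,MM,KMR}. Open problems connecting solitons with many-body clusters are discussed in \cite{FL}.

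These results do not reach the scattering states, where the limit $t\to-\infty$ is taken \emph{before} the limit $N\to\infty$. The two limits cannot be exchanged by a naive uniform estimate. The centre of mass of a cluster spreads, and for $|t|\gg\sqrt N$ the state is no longer concentrated near any one configuration of solitons.

\smallskip
We prove the mean-field prediction for \eqref{eq:H}. Theorem \ref{thm:main} gives the incoming states in norm, before, during and after the collision. It allows any number of ground state clusters with distinct velocities, together with finitely many free particles. Theorem \ref{thm:S} gives the limit of the full scattering operator when there is one cluster. No smallness of the coupling or largeness of the velocities is assumed.

The proof matches two descriptions at the time $-N^\delta$, with $\delta>0$ small. Before this time the exact clusters move freely, up to negligible errors. After it, Bogoliubov theory applies, because the number of excitations around a multi-soliton grows only polynomially.

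\section{Main results}

We first introduce the objects entering the limit, and then state the two theorems. Constants never depend on $N$ or on the phases $\theta$ below. A quantity is \emph{polynomially bounded} if it is at most $C\la t\ra^A$, or $C\la t\ra^A\la s\ra^A$ when it depends on two times. The symbol $\Oi$ means $O(|t|^{-k})$ for every $k$.

\subsection{Fock space and fluctuations}
Let $\cF$ be the bosonic Fock space over $\gH$, with the usual operators $a_x$, $a^*_x$, $\cN$, $\dG(\cdot)$ and $\Gamma(\cdot)$. Let $\one_n$ be the projection on $\gH^n$ and $H=\bigoplus_nH_n$. We write
\begin{gather*}
\sF(f)=a^*(f)+a(f),\qquad \pi(f)=a^*(f)-a(f),\qquad W(f)=e^{\pi(f)},\\
\|\Phi\|_k=\|(\cN+1)^k\Phi\|,\qquad \cK=1+\dG(1-\Delta).
\end{gather*}
Hardy's inequality gives $w(\cdot-y)^2\le-C\Delta$, hence $\|w*(fg)\|_\infty\le C\|f\|_{H^1}\|g\|$. In particular the nonlinearity in \eqref{eq:Hartree} is locally Lipschitz on $H^2$, and $H^2$ solutions are global.

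For $u\in H^2$, let $B[u]$ be the sum of $w*|u|^2$ and the operator with kernel $u(x)w(x-y)\overline{u(y)}$. Let $K[u](x,y)=u(x)w(x-y)u(y)$. The linearized Hartree operator, which is only real-linear, and the Bogoliubov Hamiltonian are
\begin{align*}
\cL[u]z&=(-\Delta+B[u])z+K[u]\bar z,\\
\bH[u]&=\dG(-\Delta+B[u])+\frac12\iint\big(K[u](x,y)a_x^*a_y^*+{\rm h.c.}\big)\dd x\dd y .
\end{align*}
Along an $H^2$ solution $u(t)$ of \eqref{eq:Hartree}, the equation $i\partial_tz=\cL[u(t)]z$ has a flow $Z(t,s)$, and the Bogoliubov equation $i\partial_t\Phi=\bH[u(t)]\Phi$ has a unitary propagator $\cU(t,s)$. They are related by
\begin{equation}\label{eq:implement}
\cU(t,s)\pi(z)\cU(s,t)=\pi(Z(t,s)z).
\end{equation}

We will use Hepp's identity \cite{Hepp,GV,RS}. Put $\cW(t)=e^{iN\mu(t)}W(\sqrt Nu(t))$, where $\dot\mu=V(u)$. If $\Phi(t)$ solves the Bogoliubov equation and all norms $\|\cK^{1/2}\Phi(t)\|_k$ are locally bounded, then
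\begin{equation}\label{eq:Hepp}
\cW(t)\Phi(t)-e^{-i(t-s)H}\cW(s)\Phi(s)=i\int_s^te^{-i(t-\tau)H}\cW(\tau)\cR(\tau)\Phi(\tau)\dd\tau ,
\end{equation}
where
$$
\cR=\iint w(x-y)\,a_x^*\Big(\frac{u(y)a_y^*+\overline{u(y)}a_y}{\sqrt N}+\frac{a_y^*a_y}{2N}\Big)a_x\dd x\dd y .
$$
By Hardy's inequality, with a constant depending on $k$ and $\|u\|_{H^1}$,
\begin{equation}\label{eq:R}
\|\cR\Phi\|_k\le CN^{-1/2}\|\cK^{1/2}\Phi\|_{k+2}.
\end{equation}

\subsection{One cluster}
Let $X=n^{-1}\sum_ix_i$ and $P=-i\sum_i\nabla_{x_i}$. The operator $H_n-P^2/n$ acts on the relative coordinates. If it has a positive ground state $\psi_n$, we set
$$
\Psi_n[\chi]=N^{3/4}\chi(\sqrt NX)\,\psi_n,\qquad\chi\in L^2(\R^3),
$$
with $\psi_n$ normalized so that $\|\Psi_n[\chi]\|=\|\chi\|$. This is a cluster whose position and velocity both have uncertainty of order $N^{-1/2}$.

\begin{proposition}[Ground state of a cluster]\label{prop:cluster}
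Let $m$ be admissible and $n=Nm+O(1)$.
\begin{itemize}
\item[(i)] For large $N$ the ground state $\psi_n$ exists, and $\|e^{c|x_1-X|}\Psi_n[\chi]\|\le C\|\chi\|$ for some $c>0$.
\item[(ii)] If $\widehat\chi\in C_c^\infty(\R^3)$, there is $\Phi^\chi\in\cF$, independent of $N$ and $n$, such that
$$
\lim_{N\to\infty}\big\|\Psi_n[\chi]-(2\pi Nm)^{1/4}\one_nW(\sqrt NQ)\Phi^\chi\big\|=0 .
$$
\item[(iii)] Let $\Phi^\chi(t)$ be the Bogoliubov evolution of $\Phi^\chi$ along $e^{i\omega t}Q$. Then $\|\cK\Phi^\chi(t)\|$ and all $\|\Phi^\chi(t)\|_k$ are polynomially bounded, and for every $k$
\begin{equation}\label{eq:locPhi}
\int\la x\ra^{k}\big(\|a_x\Phi^\chi(t)\|^2+\|\nabla_xa_x\Phi^\chi(t)\|^2\big)\dd x\le C_k\la t\ra^2 .
\end{equation}
\end{itemize}
\end{proposition}

The proof is in Section \ref{sec:cluster}.

\subsection{Multi-solitons and their fluctuations}
Fix $J\ge1$ admissible masses $m_j$, with minimizers $Q_j$ and multipliers $\omega_j$. Fix distinct velocities $v_j\in\R^3$ and arbitrary positions $b_j\in\R^3$. For $\theta\in\T^J=(\R/2\pi\mathbb Z)^J$ define
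\begin{gather*}
(\sg_j(t)f)(x)=e^{i(v_j\cdot x/2-|v_j|^2t/4)}f(x-b_j-v_jt),\\
R_j(t)=e^{i\omega_jt}\sg_j(t)Q_j,\qquad R_\theta=\sum_{j=1}^Je^{i\theta_j}R_j .
\end{gather*}

\begin{proposition}[Multi-solitons]\label{prop:multi}
For each $\theta$ there is a unique solution $u_\theta\in C(\R;H^2)$ of \eqref{eq:Hartree} with $\|u_\theta(t)-R_\theta(t)\|_{H^2}=\Oi$ as $t\to-\infty$. It is continuous in $\theta$. For fixed $t_1$ and $t,s\le t_1$, the linearized flow $Z_\theta(t,s)$ is polynomially bounded on $L^2$, and
\begin{equation}\label{eq:bilip}
\|u_\theta(t)-u_{\theta'}(t)\|\ge c|\theta-\theta'| .
\end{equation}
\end{proposition}

Here $|\theta-\theta'|$ is the distance on $\T^J$. The proof, in Section \ref{sec:multi}, is a linear version of the localized energy method of Martel and Merle \cite{MM}. For local nonlinearities, uniqueness in such a class is due to C\^ote and Friederich \cite{CF}.

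Next fix wave packets $\chi_j$ with $\widehat\chi_j\in C_c^\infty$. Fix also $\ell\ge0$ functions $f_i$ with $\widehat f_i\in C_c^\infty(\R^3\setminus\{v_1/2,\dots,v_J/2\})$, which describe free particles. Their state is
$$
\Xi(t)=a^*(e^{it\Delta}f_1)\cdots a^*(e^{it\Delta}f_\ell)|0\ra .
$$
We put the free particles and the fluctuations of the $J$ clusters in separate copies of $\cF$:
$$
\Theta_\theta(t)=\Xi(t)\otimes\bigotimes_{j=1}^Je^{i\theta_j\cN}\Gamma(\sg_j(t))\Phi^{\chi_j}(t)\in\cF^{\otimes(J+1)}=\cF(\gH^\ext),\qquad\gH^\ext=\bigoplus_{j=0}^J\gH .
$$
Here $\Phi^{\chi_j}$ is taken at mass $m_j$. The copies are glued as in \cite{DG}. Choose disjoint compact neighbourhoods $O_j$ of $v_j$ for $j\ge1$, and $O_0$ of $\bigcup_i2\operatorname{supp}\widehat f_i$. Choose $\xi_j\in C_c^\infty(\R^3;[0,1])$ with disjoint supports and $\xi_j=1$ near $O_j$. Then
$$
I_t:\gH^\ext\to\gH,\qquad I_t(g_0,\dots,g_J)=\sum_{j=0}^J\xi_j(x/t)g_j
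$$
is a contraction, and so is $\Gamma(I_t)$.

\begin{proposition}[Incoming fluctuations]\label{prop:Bog}
There is a unique solution $\Phi_\theta(t)$ of the Bogoliubov equation along $u_\theta$ such that
$$
\|\Phi_\theta(t)-\Gamma(I_t)\Theta_\theta(t)\|=\Oi\qquad\text{as }t\to-\infty .
$$
It is continuous in $\theta$, and all norms $\|\cK^{1/2}\Phi_\theta(t)\|_k$ are polynomially bounded for $t\le t_1$.
\end{proposition}

This is proved in Section \ref{sec:Bog}. As in the works of Grillakis and Machedon \cite{GM} and of Nam and Napi\'orkowski \cite{NN}, the number of excitations is estimated through linear one-body equations. A Gr\"onwall argument in Fock space would give exponential growth, which is too much here.

\subsection{Main theorems}
Let $n_j=Nm_j+O(1)$ and $\Psi_j(t)=e^{-itH}\Gamma(\sg_j(0))\Psi_{n_j}[\chi_j]$. The exact incoming and outgoing scattering states are
\begin{equation}\label{eq:wave}
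\Psi_N^\pm=\lim_{t\to\pm\infty}e^{itH}\,\Xi(t)\otimes_s\Psi_1(t)\otimes_s\cdots\otimes_s\Psi_J(t).
\end{equation}
The symmetric product is the image of the tensor product under $\Gamma(\sigma)$, where $\sigma(g_0,\dots,g_J)=\sum_jg_j$. The limits exist and have norm $\|\Xi(0)\|\prod_j\|\chi_j\|$; the proof below recovers these standard facts. Finally, let $\mathrm d\theta$ be the normalized Haar measure on $\T^J$, and put $n\cdot\theta=\sum_jn_j\theta_j$ and
$$
c_N=\prod_{j=1}^J(2\pi Nm_j)^{1/4},\qquad
\mu_\theta(t)=t\sum_jV(Q_j)+\int_{-\infty}^t\Big(V(u_\theta(s))-\sum_jV(Q_j)\Big)\dd s .
$$

\begin{theorem}[Collisions of clusters]\label{thm:main}
Assume \eqref{eq:w}, and take admissible masses, distinct velocities and wave packets as above. Then, locally uniformly in $t\in\R$,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\Big\|e^{-itH}\Psi_N^--c_N\int_{\T^J}e^{-in\cdot\theta+iN\mu_\theta(t)}\,W\big(\sqrt Nu_\theta(t)\big)\Phi_\theta(t)\dd\theta\Big\|=0 .
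\end{equation}
If $\|\Psi_N^-\|=1$, the $k$-particle density matrices of $e^{-itH}\Psi_N^-$, normalized to trace one, satisfy for all $t$ and $k$
\begin{equation}\label{eq:rdm}
\gamma_N^{(k)}(t)\to\Big(\sum_jm_j\Big)^{-k}\int_{\T^J}\big|u_\theta(t)^{\otimes k}\big\ra\big\la u_\theta(t)^{\otimes k}\big|\dd\theta
\end{equation}
in trace norm. The same holds for $\Psi_N^+$, with the asymptotic conditions imposed at $t=+\infty$.
\end{theorem}

For one cluster we can connect the two ends of the time axis. Let $J=1$, and let $v_1=b_1=0$, which is no restriction by Galilean invariance. Write $\Psi_N^\pm(f_1,\dots,f_\ell;\chi)$ for \eqref{eq:wave}. These vectors extend by continuity to all $f_i,\chi\in L^2$.

\begin{theorem}[Particles hitting a cluster]\label{thm:S}
Let $m$ be admissible and $n=Nm+O(1)$. There is a unitary operator $S$ on $L^2(\R^3)$, commuting with $\Delta$, with the following two properties.
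\begin{itemize}
\item[(i)] For every $f\in H^1$, the equation $i\partial_tz=\cL[e^{i\omega t}Q]z$ has a solution asymptotic in $H^1$ to $e^{it\Delta}f$ as $t\to-\infty$ and to $e^{it\Delta}Sf$ as $t\to+\infty$.
\item[(ii)] For all $\ell$ and all $f_1,\dots,f_\ell,\chi\in L^2(\R^3)$,
$$
\lim_{N\to\infty}\big\|\Psi_N^-(f_1,\dots,f_\ell;\chi)-\Psi_N^+(Sf_1,\dots,Sf_\ell;\chi)\big\|=0 .
$$
\end{itemize}
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}.

\begin{remark}
By Theorem \ref{thm:S}, the many-body scattering operator converges strongly to $S^{\otimes\ell}\otimes1$ on this channel. In particular, the total probability of all inelastic events (capture, excitation, knock-out and break-up) tends to zero, at every energy.
\end{remark}

\begin{remark}
For $J\ge2$ the average over $\theta$ cannot be removed. By uniqueness, $u_\theta$ and $u_{\theta'}$ are proportional only if all the differences $\theta_j-\theta'_j$ coincide. So a collision of clusters with given particle numbers is not described by a single solution of \eqref{eq:Hartree}. That independent condensates behave as if they had a random relative phase is familiar in physics \cite{JY}.
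\end{remark}

\begin{remark}
For $J\ge2$ we do not take the further limit $t\to+\infty$ in \eqref{eq:main}. That would require the large-time behaviour of $u_\theta$, which is a soliton resolution problem. Long-range potentials such as $-1/|x|$ are not covered, and we obtain no rate of convergence.
\end{remark}

\section{The ground state of a cluster}\label{sec:cluster}

In this section $m$ is admissible and $n=Nm+O(1)$.

\subsection{The Hartree minimizer}
Multiplying trial functions by $\sqrt\lambda$ shows that
\begin{equation}\label{eq:scaling}
e(\lambda m)\ge\lambda^2e(m),\qquad0\le\lambda\le1 .
\end{equation}
Since $e(m)<0$, this gives strict subadditivity at $m$. Hence minimizing sequences are precompact in $H^1$ up to translations \cite{Lions}. By uniqueness $Q$ is even, and by elliptic regularity and exponential decay it is a Schwartz function. We have
\begin{equation}\label{eq:kernel}
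hQ=0,\qquad h(xQ)=-2\nabla Q,\qquad L_+\nabla Q=0 ,
\end{equation}
and $h\ge c>0$ on $\{Q\}^\perp$ because $Q>0$ and $\sigma_{\rm ess}(h)=[\omega,\infty)$.

Let $\phi=Q/\sqrt m$ and $q=1-|\phi\ra\la\phi|$. The function $qK\phi$ is even, hence orthogonal to $\nabla Q$. By \eqref{eq:nondeg} there is a real $\zeta\perp\phi$ with $qL_+\zeta=-qK\phi$. The function $\eta=\phi/2+\zeta$ then satisfies
\begin{equation}\label{eq:eta}
L_+\eta\in\R Q,\qquad\la\eta,Q\ra\neq0 .
\end{equation}
Iterating this equation shows that $\eta$ and $\zeta$ are Schwartz functions.

Since $\la x_iQ,\partial_lQ\ra=-m\delta_{il}/2$, condition \eqref{eq:nondeg} gives
\begin{equation}\label{eq:coer0}
\la\alpha,L_+\alpha\ra+|\la xQ,\alpha\ra|^2\ge c\|\alpha\|_{H^1}^2\qquad\text{for }\alpha\perp Q .
\end{equation}
This implies the usual coercivity estimate (compare \cite{Weinstein}): for all real $\alpha,\beta\in H^1$,
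\begin{equation}\label{eq:coer}
\la\alpha,L_+\alpha\ra+\la\beta,h\beta\ra+C\big(\la Q,\alpha\ra^2+|\la xQ,\alpha\ra|^2+\la\eta,\beta\ra^2\big)\ge c\|\alpha+i\beta\|_{H^1}^2 .
\end{equation}

\subsection{Binding and exponential decay}

\begin{lemma}\label{lem:binding}
There are $R,c>0$ such that, for large $N$,
$$
\la\Psi,H_n\Psi\ra\ge(E(n)+c)\|\Psi\|^2
$$
for all $\Psi\in H^1(\R^{3n})$ supported in $\{|x_1-x_2|\ge5R\}$.
\end{lemma}

\begin{proof}
\textbf{Step 1} (Removing one particle). We claim that for $2\le k\le n$
\begin{equation}\label{eq:concave}
E(k+1)+E(k-1)\le2E(k)+C/N .
\end{equation}
Let $\psi>0$ be a normalized symmetric approximate minimizer for $H_k$. Its kinetic energy per particle is bounded. Write $\psi(x,y)=\psi'(y)g(x,y)$, where $x\in\R^3$, $y\in\R^{3(k-1)}$ and $\int g^2\dd x=1$. Then $\int g\nabla_yg\dd x=0$, so
$$
\|\nabla\psi\|^2=\|\nabla\psi'\|^2+\|\psi'\nabla g\|^2 .
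$$
For the same reason, the normalized function $\widetilde\psi=\psi'(y)g(x,y)g(x',y)$ satisfies $\|\nabla\widetilde\psi\|^2=\|\nabla\psi'\|^2+2\|\psi'\nabla g\|^2$. Adding the potential energies gives
$$
\la\widetilde\psi,H_{k+1}\widetilde\psi\ra=2\la\psi,H_k\psi\ra-\la\psi',H_{k-1}\psi'\ra+N^{-1}\la\widetilde\psi,w(x-x')\widetilde\psi\ra .
$$
The last term is at most $C/N$ by Hardy's inequality in $x$. This proves \eqref{eq:concave}.

Summing \eqref{eq:concave} yields $E(n)-E(n-1)\le(E(n)-E(n-k))/k+Ck/N$. Take $k=\lfloor\tau n\rfloor$, use \eqref{eq:LNR} and \eqref{eq:scaling}, and let $\tau\to0$. We obtain
\begin{equation}\label{eq:remove}
\limsup_{N\to\infty}\,\big(E(n)-E(n-1)\big)\le e(m)/m<0 .
\end{equation}

\textbf{Step 2} (Macroscopic splitting). Fix $\delta>0$ and put $D(u)=\frac12\iint_{|x-y|>R_0}|u(x)|^2|u(y)|^2$. By compactness of minimizing sequences, there are $R_0,\gamma>0$ such that $\|u\|^2=m$ and $\cE(u)\le e(m)+\gamma$ imply $D(u)\le\delta^2m^2/2$. Since always $D(u)\le m^2/2$, the choice $\kappa=2\gamma/m^2$ gives
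$$
\cE(u)-\kappa D(u)\ge e(m)-\kappa\delta^2m^2/2\qquad\text{whenever }\|u\|^2=m .
$$
Applying \eqref{eq:LNR} to $w$ and to $w+\kappa\one(|x|\le R_0)$, we find
\begin{equation}\label{eq:split}
H_n\ge E(n)+\frac\kappa N\,\#\{i<l:|x_i-x_l|>R_0\}-\frac{\kappa\delta^2m^2}2N-o(N).
\end{equation}

\textbf{Step 3} (Localization). Let $R\ge R_0$. Let $\vartheta:\R^3\to[0,1]$ be Lipschitz, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. For $i=1,2$ put $\nu_i=n^{-1}\sum_l\vartheta((x_i-x_l)/R)$. The gradient of $\nu_i$ in $\R^{3n}$ has length at most $C/R$. So there is a partition $\varrho_1^2+\varrho_2^2+\varrho_3^2=1$ with IMS error at most $C(\delta R)^{-2}$, such that $\nu_i\le2\delta$ on the support of $\varrho_i$ for $i=1,2$, and $\nu_1,\nu_2\ge\delta$ on the support of $\varrho_3$.

For $i=1,2$ we use $H_n\ge E(n-1)-\Delta_{x_i}+N^{-1}\sum_{l\ne i}w(x_i-x_l)$. By Hardy's inequality, $-\Delta_{x_i}$ absorbs the part of $w$ in a small fixed ball. The rest of $w$ is bounded, and on the support of $\varrho_i$ it contributes at least $-C(\delta+R^{-1})$.

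On the support of $\varrho_3\Psi$, at least $\delta^2n^2$ pairs are at distance larger than $R$. There \eqref{eq:split} gives an energy excess of order $N$. The lemma follows from \eqref{eq:remove} by taking first $\delta$ small and then $R$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}(i)]
Testing Lemma \ref{lem:binding} with two distant groups of particles gives $E(k)+E(n-k)\ge E(n)+c$ for $0<k<n$. By the HVZ and Perron--Frobenius theorems \cite{ReedSimon}, $E(n)$ is a simple eigenvalue of $H_n-P^2/n$, with a positive symmetric eigenfunction $\psi_n$.

Spreading out the centre of mass shows that the lemma also holds for $H_n-P^2/n$. Hence, for bounded Lipschitz $f$ vanishing on $\{|x|\le5R\}$,
$$
c\|f(x_1-x_2)\psi_n\|^2\le2\|(\nabla f)(x_1-x_2)\psi_n\|^2 .
$$
Take for $f$ a fixed cutoff times $e^{\min(a|x|,M)}$, with $a$ small, and let $M\to\infty$. This gives $\|e^{a|x_1-x_2|}\psi_n\|\le C\|\psi_n\|$. As $x_1-X$ is the average of the $x_1-x_l$, Jensen's inequality completes the proof.
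\end{proof}

\subsection{Convergence of the excitations}
Let $\cF_+\subset\cF$ be the Fock space over $\{\phi\}^\perp$. We use the map of Lewin, Nam, Serfaty and Solovej \cite{LNSS},
$$
U_n:\ \sum_{k=0}^n\frac{a^*(\phi)^{n-k}}{\sqrt{(n-k)!}}\,\varphi_k\mapsto\bigoplus_{k=0}^n\varphi_k ,
$$
which is unitary from $\gH^n$ onto $\one(\cN\le n)\cF_+$. Operators on this subspace are extended by zero. Let $\mathcal C\subset\cF_+$ be the span of finite symmetric products of Schwartz functions orthogonal to $\phi$. Put
\begin{gather*}
\lambda_n=\la\phi^{\otimes n},H_n\phi^{\otimes n}\ra,\qquad G_n=U_n(H_n-\lambda_n)U_n^*,\\
\bB=\dG(h+qKq)+\frac12\iint(qKq)(x,y)(a_x^*a_y^*+a_xa_y)\dd x\dd y\qquad\text{on }\cF_+ .
\end{gather*}
The explicit formula for $G_n$ and its estimates in \cite[Section 4 and Proposition 5.1]{LNSS} give the following.
\begin{itemize}
\item[(a)] $G_n\Phi\to\bB\Phi$ for $\Phi\in\mathcal C$.
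\item[(b)] $\pm(G_n-\bB)\le C\sqrt{M/N}\,\cK$ as forms on $\{\cN\le M\}$, for $1\le M\le n$.
\item[(c)] $G_n$ couples the sector $\cN=k$ only to sectors $k'$ with $|k-k'|\le2$, and the blocks with $k'\ne k$ have norm at most $C(k+1)$.
\end{itemize}
That reference treats $(n-1)/N=m$. Our mismatch of order $1/N$ adds a term linear in $a,a^*$ with coefficient $O(N^{-1/2})$, and smaller terms. This does not affect (a)--(c).

The operator $\bB$ has no gap. To create one we confine the centre of mass, which leaves $\psi_n$ unchanged. Define
$$
\bx=\sF(xQ),\qquad\bp=\sF(-i\nabla Q),\qquad\tB=\bB+|\bx|^2 .
$$
The classical symbol of $\tB$ at $\alpha+i\beta\perp\phi$ is $\la\alpha,L_+\alpha\ra+\la\beta,h\beta\ra+4|\la xQ,\alpha\ra|^2$. It is coercive by \eqref{eq:coer0}. By \cite[Theorem A.1]{LNSS}, $\tB\ge c\cK-C$, and $\tB$ has a simple isolated lowest eigenvalue $\widetilde e$ with a quasi-free eigenvector $\Phi_*$. All moments of $\cN$ are finite in $\Phi_*$, so $\Phi_*\in D(\cK)$. The vacuum component of a pure quasi-free state is nonzero, and we choose it positive.

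Let $\chi_m$ be the normalized positive ground state of $-m^{-1}\Delta+m^2|y|^2$ on $\R^3$.

\begin{lemma}\label{lem:conv}
$U_n\Psi_n[\chi_m]\to\Phi_*$ in norm.
\end{lemma}

\begin{proof}
It suffices to treat $\Psi=\Psi_n[\chi_{n/N}]$. This is the ground state of $H_n+|Y|^2$, where $Y=N^{-1/2}\sum_ix_i$. Put
$$
\Phi=U_n\Psi,\quad Y_n=U_nYU_n^*,\quad T_n=U_n(P^2/n)U_n^*,\quad e_n=E(n)-\lambda_n\le0 .
$$
Then $G_n\Phi=e_n\Phi+T_n\Phi$, and $\|T_n\Phi\|+\|Y_n\Phi\|\le C$. Let $\varepsilon_n=\la\Phi,T_n\Phi\ra+\|Y_n\Phi\|^2$. Since $\la\phi,x\phi\ra=0$,
\begin{equation}\label{eq:Yn}
Y_n=N^{-1/2}\big(a^*(x\phi)\sqrt{n-\cN}+\sqrt{n-\cN}\,a(x\phi)+\dG(qxq)\big).
\end{equation}
Thus $Y_n\to\bx$ on $\mathcal C$, which is a form core for $\tB$. By (a) and the variational principle,
\begin{equation}\label{eq:upper}
e_n+\varepsilon_n\le\widetilde e+o(1).
\end{equation}

\textbf{Step 1} (Condensation). In the state $\Psi$, each particle has bounded kinetic energy and a bounded exponential moment. So the $k$-particle density matrices are precompact in trace norm. By the quantum de Finetti theorem \cite[Theorem 2.1]{LNR}, along a subsequence they converge to $\int|f^{\otimes k}\ra\la f^{\otimes k}|\dd\nu(f)$, with $\nu$ a probability measure on the unit sphere.

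By Fatou's lemma and \eqref{eq:LNR}, $\sqrt mf$ is a minimizer for $\nu$-almost every $f$. Moreover $\|X\Psi\|\to0$, so
$$
\int|\la f,xf\ra|^2\dd\nu(f)=\lim\la\Psi,x_1\cdot x_2\Psi\ra=0 .
$$
Hence $f=\phi$ up to a phase. With $q_1$ denoting $q$ in the first variable, we conclude that $\la\Phi,\cN\Phi\ra/n=\|q_1\Psi\|^2\to0$. Also
$$
\|x_1q_1\Psi\|^2\le\|q_1\Psi\|\,\||x_1|^2q_1\Psi\|\to0 .
$$
Now use \eqref{eq:Yn}, the inequality $|\dG(qxq)|^2\le\cN\,\dG(q|x|^2q)$, and $|\sqrt{(n-\cN)/N}-\sqrt m|\le C(\cN+1)/N$. They give
\begin{equation}\label{eq:Yx}
\|(\cN+1)^{-1/2}(Y_n-\bx)\Phi\|\le CN^{-1}\|\Phi\|_1+C\|x_1q_1\Psi\|\to0 .
\end{equation}

\textbf{Step 2} (Tightness of $\cN$). For a real function $g=g(\cN)$ let
$$
[g]=\sup_k\sqrt{k+1}\,|g(k+1)-g(k)| .
$$
Then $\|[\bx,g]\|\le C[g]$, and $\|[g,[G_n,g]]\|\le C[g]^2$ by (c). Suppose that $g\sqrt{\cN+1}$ is bounded uniformly in $N$. The equation for $\Phi$ and \eqref{eq:Yx} give
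\begin{equation}\label{eq:IMS}
\begin{aligned}
\la g\Phi,(G_n+|\bx|^2)g\Phi\ra\le{}&e_n\|g\Phi\|^2+\Re\la g^2\Phi,T_n\Phi\ra+C[g]^2\\
&+\big(\|gY_n\Phi\|+C[g]+o(1)\big)^2 .
\end{aligned}
\end{equation}
Let $\vartheta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For fixed $L\ge1$ take
$$
g=(\cN+L)^{-1/2}\vartheta(\cN/(\delta N)).
$$
Then $[g]\le C/L+o(1)$, and the right side of \eqref{eq:IMS} is at most $C/L+o(1)$. If $\delta$ is a small constant, (b) shows that the left side is at least $c\la g\Phi,\cN g\Phi\ra-C/L$. Since $\|\one(\cN\ge\delta N)\Phi\|\to0$ by Step 1,
\begin{equation}\label{eq:tight}
\limsup_{N\to\infty}\|\one(\cN\ge L)\Phi\|^2\le C/L .
\end{equation}

\textbf{Step 3} (The limit). Now take $g=\vartheta(\cN/L)$, for which $[g]\le CL^{-1/2}$. By \eqref{eq:tight}, the right side of \eqref{eq:IMS} is at most $(e_n+\varepsilon_n)\|g\Phi\|^2+CL^{-1/2}+o(1)$. With (b) and \eqref{eq:upper} we get
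$$
\limsup_{N\to\infty}\la g\Phi,(\tB-\widetilde e)g\Phi\ra\le CL^{-1/2}.
$$
Let $L\to\infty$. By the gap of $\tB$ and \eqref{eq:tight}, the distance from $\Phi$ to $\mathbb C\Phi_*$ tends to zero. The vacuum component $\la\phi^{\otimes n},\Psi\ra$ of $\Phi$ is positive, so $\Phi\to\Phi_*$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cluster}(ii) and (iii)}

\textbf{Step 1} (General wave packets). Let $M_\chi=\widehat\chi/\widehat\chi_m\in C_c^\infty$, so that $\Psi_n[\chi]=M_\chi(P/\sqrt N)\Psi_n[\chi_m]$. As in \eqref{eq:Yn}, $U_n(P/\sqrt N)U_n^*\to\bp$ on $\mathcal C$, which is a core for each $s\cdot\bp$, $s\in\R^3$. So the corresponding unitary groups converge strongly. Fourier inversion and Lemma \ref{lem:conv} give
\begin{equation}\label{eq:Phiplus}
U_n\Psi_n[\chi]\to\Phi_+:=M_\chi(\bp)\Phi_* .
\end{equation}
The space $\mathcal C$ is also a core for $\bB$, by Nelson's commutator theorem with comparison operator $\bB+C(\cN+1)$. Hence $e^{-itG_n}\to e^{-it\bB}$ strongly, by (a). Passing to the limit in $e^{-itG_n}U_n\Psi_n[\chi]=e^{-ite_n}U_n\Psi_n[e^{it(N/n)\Delta}\chi]$, we find
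\begin{equation}\label{eq:free}
e^{-it\bB}\Phi_+=e^{-it\bp^2/m}\Phi_+\qquad\text{up to a phase factor.}
\end{equation}

\textbf{Step 2} (The condensate mode). Write $\cF=\cF(\mathbb C\phi)\otimes\cF_+$. The operator $\sF(\phi)$ acts on the first factor. Since $h\phi=0$,
$$
\bH[Q]+\omega\cN=\bB+\sF(\phi)\sF(qK\phi)+\tfrac12\la\phi,K\phi\ra(\sF(\phi)^2-1).
$$
Let $D=\exp(\sF(\phi)\pi(\zeta))$. On the spectral fibre $\sF(\phi)=s$ this is $W(s\zeta)$, and
$$
W(s\zeta)^*\bB W(s\zeta)=\bB+s\sF(qL_+\zeta)+s^2\la\zeta,L_+\zeta\ra .
$$
The terms linear in $s$ cancel by the choice of $\zeta$. Thus, with real constants $\kappa,\kappa'$,
\begin{equation}\label{eq:shear}
D^*(\bH[Q]+\omega\cN)D=\bB+\kappa\sF(\phi)^2+\kappa' .
\end{equation}
We define $\Phi^\chi=D\Phi_+$. By \eqref{eq:free} and \eqref{eq:shear}, up to a phase factor,
$$
\Phi^\chi(t)=e^{i\omega t\cN}D_t\,M_\chi(\bp)\Phi_*,\qquad D_t=D\,e^{-it(\kappa\sF(\phi)^2+\bp^2/m)} .
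$$

\textbf{Step 3} (Proof of (iii)). Up to a constant, $\tB$ is obtained from $\bB$ by replacing $qKq$ with $\widetilde K=qKq+2\sum_i|x_iQ\ra\la x_iQ|$. Commuting $a_x$ through the eigenvalue equation gives
$$
\big(-\Delta_x+\omega+\tB-\widetilde e\big)a_x\Phi_*=-(w*Q^2)(x)\,a_x\Phi_*-\sF(\widetilde K(x,\cdot))\Phi_* .
$$
The right side lies in $\la x\ra^{-k}L^2(\R^3;\cF_+)$ for every $k$. The kernel of $(-\Delta+\lambda)^{-1}$ and its gradient are bounded by $C|x|^{-2}e^{-c|x|}$, uniformly in $\lambda\ge\omega$. Since $\tB\ge\widetilde e$, the integral in \eqref{eq:locPhi} is finite for $\Phi_*$.

The operator $M_\chi(\bp)$ is an average of the Weyl operators $e^{is\cdot\bp}$ with a Schwartz weight, and $e^{is\cdot\bp}$ shifts $a_x$ by $s\cdot\nabla Q(x)$. So that integral is also finite for $\Phi_+$, and so are $\|\cK\Phi_+\|$ and all $\|\Phi_+\|_k$. Finally, the commutation relations show that
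$$
D_t^*a_xD_t=a_x+\sum_l g_l(x)\big(\sF(g'_l)+t\,\sF(g''_l)\big),
$$
a finite sum with Schwartz functions $g_l,g_l',g_l''$. All the bounds in (iii) follow.

\textbf{Step 4} (Proof of (ii)). Let $p(k)=e^{-Nm}(Nm)^k/k!$ for $k\ge0$, and $p(k)=0$ otherwise. By Stirling's formula and dominated convergence,
$$
(2\pi Nm)^{1/4}U_n\one_nW(\sqrt NQ)\Phi_+=(2\pi Nm)^{1/4}\sqrt{p(n-\cN)}\,\Phi_+\to\Phi_+ .
$$
In view of \eqref{eq:Phiplus}, it remains to replace $\Phi_+$ by $\Phi^\chi$. We have $\Phi^\chi-\Phi_+=\sF(\phi)\Phi'$ with $\Phi'=\pi(\zeta)\int_0^1e^{s\sF(\phi)\pi(\zeta)}\Phi_+\dd s$, and $\|\Phi'\|_1<\infty$. Conjugation by $W(\sqrt NQ)$ turns $\cN$ into $Nm+\sqrt{Nm}\,\sF(\phi)+\cN$. Therefore
$$
\one_nW(\sqrt NQ)\sF(\phi)\Phi'=(Nm)^{-1/2}\one_nW(\sqrt NQ)(n-Nm-\cN)\Phi'=O(N^{-1/2}).
$$
This still tends to zero after multiplication by $N^{1/4}$. \qed

\section{Linearization around multi-solitons}\label{sec:multi}

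\subsection{A linear estimate}
Write $(f,g)=\Re\la f,g\ra$ and $p=-i\nabla$. The operators $\cV_j(t)=\cL[e^{i\theta_j}R_j(t)]+\Delta$ are symmetric for $(\cdot,\cdot)$. On $L^2$ and on $H^1$ they satisfy
\begin{equation}\label{eq:Vloc}
\big\|\la x-v_jt\ra^k\,\cV_j(t)\,\la x-v_jt\ra^k\big\|\le C_k .
\end{equation}

\begin{lemma}\label{lem:linear}
For $t,s\le t_1$, the flow of $i\partial_tz=(-\Delta+\sum_j\cV_j(t))z$ is polynomially bounded on $H^1$ and on $L^2$. The $L^2$ bound persists if a bounded real-linear operator of norm $\Oi$ is added to the generator.
\end{lemma}

\begin{proof}
On compact time intervals there is nothing to prove, so let $t,s\le-T_0$ with $T_0$ large. By density we may take $H^2$ solutions.

Choose smooth functions $v:\R^3\to\R^3$ and $\omega:\R^3\to[\min_j\omega_j,\infty)$, constant outside a compact set and equal to $v_j$ and $\omega_j$ near the point $v_j$. Define first-order operators and an energy by
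\begin{gather*}
M(t)=\big(p-\tfrac12v(x/t)\big)^2+\omega(x/t)-p^2,\qquad M_j=\omega_j+\tfrac14|v_j|^2-v_j\cdot p,\\
F(t)=\Big(z,\Big(-\Delta+M+\sum_j\cV_j\Big)z\Big).
\end{gather*}
Since $\partial_tR_j=iM_jR_j$, we have $(z,\dot\cV_jz)=-2(iM_jz,\cV_jz)$. Hence
$$
\dot F=(z,\dot Mz)+(z,i[M,\Delta]z)+2\sum_j\big(i(M-M_j)z,\cV_jz\big).
$$
The coefficients of $\dot M$ and $[M,\Delta]$ are $O(1/|t|)$. Those of $M-M_j$ vanish for $|x-v_jt|\le c|t|$. With \eqref{eq:Vloc} we get
\begin{equation}\label{eq:Fdot}
|\dot F|\le C|t|^{-1}\|z\|_{H^1}^2 .
\end{equation}

To control the zero modes, write $z=e^{i\theta_j+i\omega_jt}\sg_j(t)(\alpha_j+i\beta_j)$ with real $\alpha_j,\beta_j$. Put
$$
A_j=\big(\la xQ_j,\alpha_j\ra,\la\eta_j,\beta_j\ra\big),\qquad B_j=\big(\la Q_j,\alpha_j\ra,\la\nabla Q_j,\beta_j\ra\big).
$$
Apart from the terms $\cV_l$ with $l\neq j$, the equation reads $\dot\alpha_j=h_j\beta_j$, $\dot\beta_j=-L_{+,j}\alpha_j$. So \eqref{eq:kernel}, \eqref{eq:eta} and \eqref{eq:Vloc} give
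\begin{equation}\label{eq:ABdot}
|\dot B_j|\le\Oi\|z\|,\qquad|\dot A_j|\le C|B_j|+\Oi\|z\| .
\end{equation}

Take a smooth partition $\sum_{j=0}^J\varrho_j^2=1$ such that, for $j\ge1$, $\varrho_j=1$ near $v_j$ and $(v,\omega)=(v_j,\omega_j)$ on the compact support of $\varrho_j$. Localizing $F$ with the functions $\varrho_j(x/t)$ costs $O(t^{-2})\|z\|^2$. The piece $j=0$ is coercive, and \eqref{eq:coer} applies to the others. Thus, for a large constant $C_0$,
$$
G:=F+C_0\sum_j\big(|A_j|^2+t^2|B_j|^2\big)\ge c\Big(\|z\|_{H^1}^2+\sum_j\big(|A_j|^2+t^2|B_j|^2\big)\Big).
$$
Also $G\le Ct^2\|z\|_{H^1}^2$. By \eqref{eq:Fdot} and \eqref{eq:ABdot}, $|\dot G|\le CG/|t|$. Integration gives the $H^1$ bound, in both time directions.

The flow preserves $\Im\la\cdot,\cdot\ra$. By duality it is polynomially bounded on $H^{-1}$, and by interpolation on $L^2$. The last statement follows from Duhamel's formula and Gr\"onwall's inequality, because $\la t\ra^{2A}$ times the norm of the perturbation is integrable for every $A$.
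\end{proof}

\subsection{Proof of Proposition \ref{prop:multi}}
The velocities are distinct, so $\cL[R_\theta]$ differs from $-\Delta+\sum_j\cV_j$ by $\Oi$. Its flow $Z^0(t,s)$ is therefore polynomially bounded on $L^2$. The same is true on $H^2$, say with exponent $A$. Indeed, $\dot z$ solves the same equation with a source of norm at most $C\|z\|$, and $\|z\|_{H^2}$ is comparable to $\|\dot z\|+\|z\|$.

For $u=R_\theta+r$, equation \eqref{eq:Hartree} becomes $i\dot r=\cL[R_\theta]r+\epsilon_\theta+\mathcal Q_\theta(r)$. Here $\epsilon_\theta$ and $\nabla_\theta\epsilon_\theta$ are $\Oi$ in $H^2$, and $\mathcal Q_\theta$ collects the quadratic and cubic terms. Solutions with $r=\Oi$ are those of
$$
r(t)=-i\int_{-\infty}^tZ^0(t,s)\big(\epsilon_\theta+\mathcal Q_\theta(r)\big)(s)\dd s
$$
which have this decay. Let $k>2A+1$. For large $T_0$, the right side is a contraction on the unit ball of the norm $\sup_{t\le-T_0}|t|^k\|r(t)\|_{H^2}$. Inserting the fixed point $r_\theta$ improves the exponent $k$ to $2k-2A-1$, so $r_\theta=\Oi$ by iteration. This proves existence and uniqueness. The bound on $Z_\theta$ now follows from Lemma \ref{lem:linear}.

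The difference $\rho=r_\theta-r_{\theta'}$ solves the linear equation with a source of $H^2$ norm $\Oi(|\theta-\theta'|+\|\rho\|_{H^2})$. Hence $\|\rho(t)\|_{H^2}\le C|t|^{-1}|\theta-\theta'|$ for $t\le-T_0$, which gives continuity in $\theta$. Since $\|R_\theta-R_{\theta'}\|\ge c|\theta-\theta'|$ for large $|t|$, we get \eqref{eq:bilip} for $t\le-T_0$, after enlarging $T_0$. It extends to $t\le t_1$, because the Hartree flow and its inverse are Lipschitz in $L^2$ on bounded subsets of $H^1$. \qed

\section{Bogoliubov dynamics with data at infinity}\label{sec:Bog}

\subsection{Growth of the number of excitations}

\begin{lemma}\label{lem:moments}
Let $\cU$ be the Bogoliubov propagator along $u_\theta$. For $t,s\le t_1$, $\cU(t,s)$ is polynomially bounded with respect to each norm $\|\cdot\|_k$, $k\in\mathbb Z$, and with respect to $\|\cK\,\cdot\|$.
\end{lemma}

\begin{proof}
Write $Z_\theta(t,s)z=Z_1z+Z_2\bar z$ with complex-linear $Z_1,Z_2$. Let $Z_0$ be the unitary propagator of $-\Delta+B[u_\theta(t)]$. Then
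$$
Z_\theta(t,s)z-Z_0(t,s)z=-i\int_s^tZ_0(t,\tau)K[u_\theta(\tau)]\,\overline{Z_\theta(\tau,s)z}\dd\tau .
$$
The Hilbert--Schmidt norm of $K[u_\theta]$ is bounded. So, by Proposition \ref{prop:multi}, $\Lambda=1+\|Z_1\|^2+\|Z_2\|_{\rm HS}^2$ is polynomially bounded.

By \eqref{eq:implement}, $\cU^*(\cN+1)\cU$ is a quadratic operator. Its constant term, the norm of its one-body part and the Hilbert--Schmidt norm of its pairing kernel are at most $C\Lambda$. Its $k$-th power is therefore bounded relative to $(\cN+1)^k$, and $\|\cU\Phi\|_k\le C_k\Lambda^k\|\Phi\|_k$ for $k\ge0$ (see also \cite{BPPS}). Negative $k$ follow by duality.

Finally, $\partial_tu_\theta$ is bounded in $L^2$. Hence $\bH(t)=\bH[u_\theta(t)]$ satisfies $\|\dot\bH\Phi\|+\|(\bH-\cK)\Phi\|\le C\|\Phi\|_1$. Along a solution,
$$
\|\bH(t)\Phi(t)\|\le\|\bH(s)\Phi(s)\|+C\Big|\int_s^t\|\Phi(\tau)\|_1\dd\tau\Big| ,
$$
and the last claim follows.
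\end{proof}

\subsection{Proof of Proposition \ref{prop:Bog}}
We omit $\theta$ from the notation. For an operator $r$ from $\gH^\ext$ to $\gH$, let $\dG(I_t,r)$ be the sum of all tensor products with one factor $r$ and all other factors $I_t$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dGamma}
\|\dG(I_t,r)\Theta\|_{k-1/2}\le\|\dG(r^*r)^{1/2}\Theta\|_k .
\end{equation}
We will apply this to
$$
r_t=-\Delta I_t+I_t\Delta-i\partial_tI_t .
$$
For $|t|\ge1$ this is a first-order operator with bounded coefficients, and its $j$-th component vanishes where $x/t\in O_j$. By \eqref{eq:locPhi} for $j\ge1$, and by non-stationary phase for $j=0$,
\begin{equation}\label{eq:rTheta}
\la\Theta(t),\dG(r_t^*r_t)\Theta(t)\ra=\Oi .
\end{equation}

By Galilean covariance, $i\partial_t\Theta=\bH^\ext\Theta$. Here $\bH^\ext$ is the sum of $\dG(-\Delta)$ in the zeroth factor and $\bH[e^{i\theta_j}R_j]$ in the $j$-th factor. Call its coefficients $B^\ext$ and $K^\ext$. We have $\Gamma(I_t)a^*(g)=a^*(I_tg)\Gamma(I_t)$ and $a(f)\Gamma(I_t)=\Gamma(I_t)a(I_t^*f)$. These give
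\begin{align*}
\bH[u]\Gamma(I_t)&-\Gamma(I_t)\bH^\ext-i\partial_t\Gamma(I_t)=\dG\big(I_t,\;r_t+B[u]I_t-I_tB^\ext\big)\\
&+\mathcal P\big(K[u]-(I_t\otimes I_t)K^\ext\big)\Gamma(I_t)+\Gamma(I_t)\,\mathcal P\big((I_t^*\otimes I_t^*)K[u]-K^\ext\big)^* ,
\end{align*}
where $\mathcal P(k)=\frac12\iint k(x,y)a_x^*a_y^*$. By Proposition \ref{prop:multi} and the decay of the $Q_j$, the operator $B[u]I_t-I_tB^\ext$ has norm $\Oi$. For the same reason both kernels in the second line have $L^2$ norm $\Oi$. With \eqref{eq:dGamma}, \eqref{eq:rTheta} and Proposition \ref{prop:cluster}(iii), the vector $G(t)=\Gamma(I_t)\Theta(t)$ satisfies
$$
\|(i\partial_t-\bH[u(t)])G(t)\|_{-1}=\Oi .
$$
Moreover $\|\cK G(t)\|$ and all $\|G(t)\|_k$ are polynomially bounded, again by \eqref{eq:dGamma}.

For $t\le-1$ and $l\ge0$ put $t^{(l)}=2^lt$ and
$$
d_l(t)=\cU(t,t^{(l+1)})G(t^{(l+1)})-\cU(t,t^{(l)})G(t^{(l)}).
$$
Duhamel's formula and Lemma \ref{lem:moments} give $\|d_l\|_{-1}=O(|t^{(l)}|^{-\infty})$. They also show that $\|\cK d_l\|$ and all $\|d_l\|_k$ are bounded by powers of $|t^{(l)}|$. Since
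$$
\|d\|_k^2\le\|d\|_{-1}\|d\|_{2k+1},\qquad\|\cK^{1/2}d\|_k^2\le\|\cK d\|\,\|d\|_{2k},
$$
we get $\|\cK^{1/2}d_l\|_k=O(|t^{(l)}|^{-\infty})$ for all $k$. The same holds with $t^{(l+1)}$ replaced by any time between $t^{(l+1)}$ and $t^{(l)}$. Hence
$$
\Phi(t)=\lim_{s\to-\infty}\cU(t,s)G(s)=G(t)+\sum_{l\ge0}d_l(t)
$$
exists and has the stated bounds. For $-1\le t\le t_1$, apply the same argument to $\cU(t,-1)d_l(-1)$. The convergence is uniform in $\theta$, which gives continuity. Uniqueness follows from the unitarity of $\cU$. \qed

\section{Proofs of the main theorems}\label{sec:proof}

Fixing a particle number by a phase integral of coherent states is a device used by Rodnianski and Schlein \cite{RS}. Here it produces the factor $c_N\sim N^{J/4}$, which for $J\ge2$ is not compensated by \eqref{eq:R}. The following lemma removes this loss.

\begin{lemma}[Almost orthogonality]\label{lem:ortho}
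If $\|g_\theta-g_{\theta'}\|\ge c|\theta-\theta'|$ on $\T^J$, then for every measurable family $\Phi_\theta\in\cF$
$$
\Big\|\int_{\T^J}W(\sqrt Ng_\theta)\Phi_\theta\dd\theta\Big\|\le CN^{-J/4}\sup_\theta\|\Phi_\theta\|_J .
$$
\end{lemma}

\begin{proof}
For $g\ne0$, the operator $W(g)$ shifts $\sF=\sF(g/\|g\|)$ by $2\|g\|$. Also $\|\la\sF\ra^{2J}\Phi\|\le C\|\Phi\|_J$. Hence
$$
|\la\Phi,W(g)\Phi'\ra|\le C\sup_{s\in\R}\frac{\|\Phi\|_J\|\Phi'\|_J}{\la s\ra^{2J}\la s+2\|g\|\ra^{2J}}\le C\frac{\|\Phi\|_J\|\Phi'\|_J}{(1+\|g\|)^{2J}} .
$$
Expand the square of the norm and use $\int(1+c\sqrt N|\theta|)^{-2J}\dd\theta\le CN^{-J/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s=-N^\delta$, with $\delta>0$ small. Put $\cW_\theta(t)=e^{iN\mu_\theta(t)}W(\sqrt Nu_\theta(t))$ and
$$
\Psi^\ext(t)=\Xi(t)\otimes\Psi_1(t)\otimes\cdots\otimes\Psi_J(t)\in\cF(\gH^\ext).
$$

\textbf{Step 1} (From $-\infty$ to $s$). We have
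$$
\Psi_j(t)=e^{-itE(n_j)}\Gamma(\sg_j(t))\Psi_{n_j}\big[e^{it(N/n_j)\Delta}\chi_j\big].
$$
In this state the velocity of the centre of mass lies within $O(N^{-1/2})$ of $v_j$. Fix $c>0$. Non-stationary phase and Proposition \ref{prop:cluster}(i) give
$$
\|\one(|x_1-v_jt|\ge c|t|)\Psi_j(t)\|=\Oi ,
$$
uniformly for large $N$. Hardy's inequality gives $\|\Delta_{x_1}\Psi_j(t)\|\le\|H\Psi_j(t)\|+CN\le CN$. Integrating by parts, we get the same localization for $\nabla_{x_1}\Psi_j(t)$, with an extra factor $\sqrt N$. Consequently
\begin{equation}\label{eq:rPsi}
\la\Psi^\ext(t),\dG(r_t^*r_t)\Psi^\ext(t)\ra\le N^2\,\Oi .
\end{equation}
For fixed $N$, the localization also shows that $(\Gamma(\sigma)-\Gamma(I_t))\Psi^\ext(t)\to0$ and $\|\Gamma(I_t)\Psi^\ext(t)\|\to\|\Psi^\ext(0)\|$. So we may use $\Gamma(I_t)$ in \eqref{eq:wave}.

The vector $(H-i\partial_t)\Gamma(I_t)\Psi^\ext(t)$ consists of three terms. The first is $\dG(I_t,r_t)\Psi^\ext(t)$, which is controlled by \eqref{eq:dGamma} and \eqref{eq:rPsi}. The second is the interaction between particles in different copies. The cutoffs keep these at distance at least $c|t|$, so its norm is $N\,\Oi$. The third is the interaction among the $\ell$ free particles. Its norm is at most $CN^{-1}|t|^{-3/2}$, since $w\in L^2$ and $\|e^{it\Delta}f_i\|_\infty\le C|t|^{-3/2}$. By Cook's argument, $\Psi_N^-$ exists and
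\begin{equation}\label{eq:step1}
\|e^{-isH}\Psi_N^--\Gamma(I_s)\Psi^\ext(s)\|\le N^2O(|s|^{-\infty})+CN^{-1}\to0 .
\end{equation}

\textbf{Step 2} (The separate clusters at time $s$). Apply Proposition \ref{prop:cluster}(ii) at time zero. Then apply \eqref{eq:Hepp} and \eqref{eq:R} along the single soliton $R_j$, and recall that $\one_{n_j}$ commutes with $H$. For some fixed $A$,
\begin{align*}
\Psi_j(s)={}&(2\pi Nm_j)^{1/4}e^{iNV(Q_j)s}\,\one_{n_j}W(\sqrt NR_j(s))\Gamma(\sg_j(s))\Phi^{\chi_j}(s)\\
&+o(1)+O(N^{-1/4}|s|^A).
\end{align*}
We require $A\delta<1/4$. Insert $\one_{n_j}=\int_\T e^{i\theta_j(\cN-n_j)}\dd\theta_j$ and take the tensor product. With $R_\theta^\ext=(0,e^{i\theta_1}R_1(s),\dots,e^{i\theta_J}R_J(s))$, we obtain
\begin{equation}\label{eq:step2}
\Psi^\ext(s)=c_N\int e^{-in\cdot\theta+iNs\sum_jV(Q_j)}\,W(\sqrt NR_\theta^\ext)\Theta_\theta(s)\dd\theta+o(1).
\end{equation}

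\textbf{Step 3} (Gluing). Let $g_\theta\in\gH^\ext$ be obtained from $R_\theta^\ext$ by restricting its $j$-th component to $\{x/s\in O_j\}$. Then $I_s^*I_sg_\theta=g_\theta$, and therefore
$$
\Gamma(I_s)W(\sqrt Ng_\theta)=W(\sqrt NI_sg_\theta)\Gamma(I_s).
$$
By Propositions \ref{prop:multi} and \ref{prop:Bog}, each of the differences
$$
R_\theta^\ext-g_\theta,\quad I_sg_\theta-u_\theta(s),\quad\Gamma(I_s)\Theta_\theta(s)-\Phi_\theta(s),\quad s\sum_jV(Q_j)-\mu_\theta(s)
$$
is $O(|s|^{-\infty})$, hence smaller than any power of $1/N$. We also have the elementary bound
$$
\|(W(f)-W(g))\Phi\|\le C\|f-g\|(1+\|f\|)\|\Phi\|_{1/2}.
$$
Apply the contraction $\Gamma(I_s)$ to \eqref{eq:step2} and use \eqref{eq:step1}. The result is
$$
e^{-isH}\Psi_N^-=c_N\int e^{-in\cdot\theta}\,\cW_\theta(s)\Phi_\theta(s)\dd\theta+o(1).
$$

\textbf{Step 4} (The collision). Use \eqref{eq:Hepp} along each $u_\theta$, and integrate over $\theta$ before taking norms. The norm in \eqref{eq:main} is then at most
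$$
o(1)+c_N\int_s^t\Big\|\int e^{-in\cdot\theta}\,\cW_\theta(\tau)\cR_\theta(\tau)\Phi_\theta(\tau)\dd\theta\Big\|\dd\tau .
$$
By \eqref{eq:bilip}, Lemma \ref{lem:ortho} applies for each $\tau$. Together with \eqref{eq:R} and Proposition \ref{prop:Bog}, it bounds the second term by $CN^{-1/2}|s|^{A'}$, with $A'$ independent of $\delta$. Choosing also $A'\delta<1/2$ proves \eqref{eq:main}.

\textbf{Step 5} (Density matrices). Fix $t$. For $F\in C(\T^J)$ put
$$
\mathcal T_NF=c_N\int F(\theta)e^{-in\cdot\theta}\,\cW_\theta(t)\Phi_\theta(t)\dd\theta .
$$
By Lemma \ref{lem:ortho}, $\|\mathcal T_NF\|\le C\|F\|_\infty$. For $l\in\mathbb Z^J$, \eqref{eq:main} shows that $\mathcal T_Ne^{-il\cdot\theta}$ approximates the scattering state with cluster sizes $n_j+l_j$. These scattering states are orthonormal, because $\Gamma(I_\tau)\Psi^\ext(\tau)$ has exactly $n_j+l_j$ particles in the support of $\xi_j(\cdot/\tau)$. By density of trigonometric polynomials, $\|\mathcal T_NF\|^2\to\int|F|^2\dd\theta$ for all continuous $F$.

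Adding $\tau$ to all the $\theta_j$ multiplies $u_\theta$ by $e^{i\tau}$ and $\Phi_\theta$ by $e^{i\tau(\cN-\ell)}$. So $\mathcal T_N1$ has exactly $\ell+\sum_jn_j$ particles, like $\Psi_N^-$. On this sector $N^{-k/2}a(g)^k$ is uniformly bounded, for each $g\in\gH$. Commuting it through the Weyl operators and using Lemma \ref{lem:ortho}, we get
$$
N^{-k}\|a(g)^ke^{-itH}\Psi_N^-\|^2=\big\|\mathcal T_N\la g,u_\theta(t)\ra^k\big\|^2+o(1)\to\int|\la g,u_\theta(t)\ra|^{2k}\dd\theta .
$$
An operator on $\gH^k$ is determined by its expectations in the vectors $g^{\otimes k}$. Hence \eqref{eq:rdm} holds weakly. Both sides are positive with trace one, so it holds in trace norm. The proof for $\Psi_N^+$ is the same with time reversed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
\textbf{Step 1} (One-body wave operators). For $y=e^{-i\omega t}z=\alpha+i\beta$, the linearized equation is $i\dot y=\cL y$, where $\cL y=L_+\alpha+ih\beta$. The free equation is $i\dot y=h_0y$, where $h_0=-\Delta+\omega$. By \eqref{eq:kernel} and \eqref{eq:eta}, the real subspace
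$$
\cX=\big\{y\in H^1:\ \la Q,\alpha\ra=\la\eta,\beta\ra=0,\ \la xQ,\alpha\ra=\la\nabla Q,\beta\ra=0\big\}
$$
is invariant. By \eqref{eq:coer}, the conserved form $(y,\cL y)$ defines a Hilbert norm on $\cX$ equivalent to the $H^1$ norm. On $H^1$ we use the form $(y,h_0y)$.

Let $\mathcal D=\{f:\widehat f\in C_c^\infty(\R^3\setminus\{0\})\}$, which is dense in $H^1$. For $f\in\mathcal D$ we have $\|(\cL-h_0)e^{-ith_0}f\|_{H^1}=\Oi$. Lemma \ref{lem:linear} and Cook's argument give solutions $y_\pm$ with
\begin{equation}\label{eq:ypm}
\|y_\pm(t)-e^{-ith_0}f\|_{H^1}=\Oi\qquad\text{as }t\to\pm\infty .
\end{equation}
Put $Z_\pm f=y_\pm(0)$. Along $y_\pm$ the functionals defining $\cX$ are affine in $t$ and tend to zero, so they vanish. By conservation of energy, $Z_\pm$ extend to real-linear isometries $H^1\to\cX$ which intertwine the two flows. For all $f\in H^1$, the norm in \eqref{eq:ypm} then tends to zero.

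\textbf{Step 2} (The ranges agree). Complexify $\cX$ and $H^1$. Let $T$ and $T_0$ be the self-adjoint generators of the two flows, whose domains consist of $H^3$ functions. Let $\iota$ be the inclusion of $\cX$ in $H^1$. We use Pearson's theorem \cite[Theorem XI.7]{ReedSimon}: if $\mathcal J$ is bounded and $T_0\mathcal J-\mathcal JT$ is trace class, then $e^{itT_0}\mathcal Je^{-itT}$ has strong limits as $t\to\pm\infty$ on the absolutely continuous subspace of $T$.

Take $\mathcal J=(T_0+i)^{-1}\iota(T+i)^{-1}$. By \eqref{eq:Vloc}, $T_0\iota-\iota T=\la x\ra^{-2}\cV\la x\ra^{-2}$ with $\cV$ bounded on $H^1$. In three dimensions $\la x\ra^{-2}(1-\Delta)^{-1}$ and $(1-\Delta)^{-1}\la x\ra^{-2}$ are Hilbert--Schmidt on $H^1$. So the trace condition holds, and $\mathcal J-\iota(T+i)^{-2}$ is compact. It follows by density that $e^{itT_0}\iota e^{-itT}$ converges strongly on the absolutely continuous subspace. By intertwining, that subspace contains the range of $Z_-$.

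Thus the solution with initial value $Z_-f$ is asymptotic, as $t\to+\infty$, to $e^{-ith_0}g$ for some $g\in H^1$. The solution with initial value $Z_-f-Z_+g\in\cX$ tends to zero and has constant norm, so it vanishes. Exchanging the roles of $\pm$, we see that $Z_+$ and $Z_-$ have the same range.

The map $S=Z_+^{-1}Z_-$ is therefore a real-linear bijection of $H^1$. It commutes with $e^{-ith_0}$ and preserves $\Im\la\cdot,\cdot\ra$. Its antilinear part, composed with complex conjugation, intertwines $h_0$ with $-h_0$. These have disjoint spectra, so the antilinear part is zero. Hence $S$ is complex-linear, preserves the $L^2$ inner product, and extends to a unitary on $L^2$. This proves (i).

\textbf{Step 3} (Many-body states). For $f\in H^1$ define
$$
a_\pm^*(f)=\tfrac12\big(\pi(Z_\pm f)-i\pi(Z_\pm(if))\big).
$$
Since $S$ is complex-linear, $a_-^*(f)=a_+^*(Sf)$.

Let $f_i\in\mathcal D$ and $\widehat\chi\in C_c^\infty$. Recall that $a^*(f)=\frac12(\pi(f)-i\pi(if))$. By \eqref{eq:implement}, \eqref{eq:ypm} and Proposition \ref{prop:cluster}(iii), as $t\to\pm\infty$,
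\begin{align*}
\cU(t,0)\prod_ia_\pm^*(f_i)\,\Phi^\chi&=\prod_ia^*(e^{it\Delta}f_i)\,\Phi^\chi(t)+\Oi\\
&=\Gamma(I_t)\Theta_0(t)+\Oi .
\end{align*}
In the last step we used $(1-\Gamma(\xi))^2\le\dG(1-\xi)$ for $\xi=\xi_1(\cdot/t)$, the bound \eqref{eq:locPhi}, and interpolation with the moments of $\cN$. By uniqueness in Proposition \ref{prop:Bog}, the fluctuation vector at time zero is $e^{i\theta(\cN-\ell)}\prod_ia_\pm^*(f_i)\Phi^\chi$. Theorem \ref{thm:main} now reads
$$
\Psi_N^\pm(f_1,\dots,f_\ell;\chi)=c_N\one_{n+\ell}W(\sqrt NQ)\prod_ia_\pm^*(f_i)\,\Phi^\chi+o(1).
$$
The left side and the first term on the right are bounded by $C\prod_i\|f_i\|_{H^1}$, uniformly in $N$; for the latter use Lemma \ref{lem:ortho}. So the formula extends to all $f_i\in H^1$. Since $a_-^*(f_i)=a_+^*(Sf_i)$, we obtain (ii) for $f_i\in H^1$ and $\widehat\chi\in C_c^\infty$. The general case follows by density, because $S$ is unitary and $\|\Psi_N^\pm\|\le\sqrt{\ell!}\,\|\chi\|\prod_i\|f_i\|$.
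\end{proof}

\end{document}
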